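# Global weak solutions for compressible finite-strain viscoelasticity without higher gradients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence of finite-energy weak solutions, for data of any size, to the three-dimensional Eulerian equations of compressible finite-strain viscoelastodynamics. The equations contain no hyperviscosity, strain gradient or stress diffusion, and the stored energy need not satisfy any convexity condition. The theorem covers neo-Hookean and Mooney–Rivlin materials with Jeffreys or viscoplastic rheology. It also covers frame-indifferent Kelvin–Voigt solids whose shear energy has Hencky growth at infinity. The same proof gives global weak solutions of the compressible Navier–Stokes equations with a bounded, uniformly elliptic viscosity tensor that may depend on the density and be arbitrarily anisotropic.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz domain. Let $\tau>0$ be arbitrary, $Q=(0,\tau)\times\Omega$, and $g\in L^\infty(Q;\mathbb R^3)$. We study
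$$
\begin{aligned}
&\partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)=\operatorname{div}\big(T(F)+\mathbb D(F)\nabla v\big)+\rho g,\qquad v|_{\partial\Omega}=0,\\
&\partial_tF+v\cdot\nabla F=(\nabla v-\Lambda(F))F,\qquad \rho=1/\det F,\qquad T=D\varphi(F)F^\top+\varphi(F)I .
\end{aligned}\tag{1}
$$
Here $\varphi$ is the stored energy per unit current volume, $\mathbb D$ is the viscosity tensor, and $\Lambda$ is a trace-free inelastic rate. The Kelvin–Voigt solid has $\Lambda=0$. For isotropic $\varphi$, the Jeffreys rheology has $\Lambda=R\operatorname{dev}T$ with $R>0$.

### 1.1 Previous results

**Viscoelasticity.** Roubíček [25] constructs weak solutions for these two rheologies and polyconvex $\varphi$. He adds a hyperstress $|\nabla^2v|^{p-2}\nabla^2v$ with $p>3$, and a gradient term in the flow rule. The Lagrangian large-data theory also relies on higher gradients [4, 24], and the recent paper [29] notes that they are still needed beyond one dimension.

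Without higher gradients, the known results give:

- local solutions [17] and solutions near equilibrium [16];
- measure-valued solutions [11];
- weak solutions for viscous stresses that violate frame indifference [14].

Antman [1] and Ball [2] discuss this difficulty. For incompressible fluids, there is a large-data theory for corotational and Giesekus-type models [9, 20, 23]. The compressible large-data results I know use stress diffusion or a scalar elastic stress [8, 22].

**Compressible Navier–Stokes.** For constant isotropic viscosity and pressure $\rho^\gamma$, existence is due to Lions [19] for $\gamma\ge9/5$ and to Feireisl, Novotný and Petzeltová [13] for $\gamma>3/2$. Recent preprints reach $\gamma>4/3$ [15] and $\gamma>9/8$ [21].

Bresch and Jabin [6] treat non-monotone pressures and small anisotropy. Bresch and Burtea [5] remove the smallness for the quasi-stationary Stokes system and leave the case with inertia open.

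For density-dependent viscosities, the multidimensional large-data theory without symmetry requires special structure. It uses either the Bresch–Desjardins relation [7, 18, 28] or, in two dimensions, a constant shear viscosity [27].

### 1.2 The theorem for solids

Let $Z=GL^+(3)$. For $b\in C^1(Z)$ put
$$\mathcal Ab=Db(F)F^\top,\qquad \mathcal Tb=\mathcal Ab+bI .$$
Thus $T=\mathcal T\varphi$ and $\mathcal T\rho=0$. Write $p=-\frac13\operatorname{tr}T$ and $d=\Lambda:T$. We assume:

**(H1)** $\varphi\in C^2(Z)$, $\varphi\ge1$, the sublevel sets of $\varphi$ are compact in $Z$, and $\rho^2\le C\varphi$.

**(H2)** $|T|+|\mathcal Ap|\le C\varphi$.

**(H3)** $\Lambda$ is locally Lipschitz and trace-free, $d\ge0$, and $|\operatorname{dev}T|^2+|\Lambda|^2\le C(\varphi+d)$.

**(H4)** $\mathbb D$ is bounded and locally Lipschitz on $Z$. Moreover $\mathbb DL:L\ge\mathfrak q(L)$ for a fixed quadratic form $\mathfrak q$ with $\mathfrak q(a\otimes\xi)\ge\alpha|a|^2|\xi|^2$, where $\alpha>0$.

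By Plancherel's theorem, $\int_{\mathbb R^3}\mathfrak q(\nabla w)\ge\alpha\int_{\mathbb R^3}|\nabla w|^2$. Hypothesis (H4) includes the Newtonian stress $2\mu\operatorname{dev}\operatorname{sym}\nabla v+\lambda(\operatorname{div}v)I$ with bounded, locally Lipschitz coefficients $\mu\ge\mu_0>0$ and $\lambda\ge0$.

All evolution equations below hold in $\mathcal D'([0,\tau)\times\Omega)$ and include their initial data.

**Theorem 1.** *Assume (H1)–(H4). Let $F_0:\Omega\to Z$ and $v_0$ be measurable, with $E_0=\int_\Omega\big(\frac12\rho_0|v_0|^2+\varphi(F_0)\big)<\infty$. Then there exist $v\in L^2(0,\tau;H^1_0)$ and a measurable $F:Q\to GL^+(3)$ with the following properties.*

1. *The momentum equation in (1) holds, and $\partial_t\rho+\operatorname{div}(\rho v)=0$, where $\rho=1/\det F$.*
2. *The equation for $F$ holds in the renormalized sense: for all $b\in C_c^1(Z)$,*
$$\partial_tb(F)+\operatorname{div}(b(F)v)=\mathcal Tb:\nabla v-\mathcal Ab:\Lambda .\tag{2}$$
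*If $|F|^2\le C(\varphi+d)$ on $Z$, it also holds in the sense of distributions.*
3. *For a.e. $t$,*
$$\int_\Omega\big(\tfrac12\rho|v|^2+\varphi\big)(t)+\int_0^t\!\!\int_\Omega\big(\mathbb D\nabla v:\nabla v+d\big)\le E_0+\int_0^t\!\!\int_\Omega\rho g\cdot v .\tag{3}$$

In the following examples $J=\det F$, $F_{\rm iso}=J^{-1/3}F$, $c_1,c_3,c_4>0$ and $c_2\ge0$.

**(a) The system of [25] with both gradient terms removed.** Take $\Lambda=R\operatorname{dev}T$ and the neo-Hookean or Mooney–Rivlin energy
$$\varphi=1+J^{-i}\big(c_1|F_{\rm iso}|^2+c_2|\operatorname{Cof}F_{\rm iso}|^2+c_3(J-1)^2+c_4J^{-2}\big).$$
The bracket is an energy per current volume if $i=0$, and per reference volume if $i=1$.

Every product $m$ of powers of $J$, $|F|$ and $|F^{-1}|$ satisfies $|\mathcal Am|+|\mathcal A\mathcal Am|\le Cm$. This gives (H2). Hypothesis (H3) holds because $d=R|\operatorname{dev}T|^2$.

**(b) Viscoplastic solids.** The same energies are allowed with
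$$\Lambda=R\,(|\operatorname{dev}T|-\sigma_Y)_+\operatorname{dev}T/|\operatorname{dev}T|.$$
This material is exactly Kelvin–Voigt below the yield stress $\sigma_Y$, which is arbitrary.

**(c) Kelvin–Voigt solids.** Take $\Lambda=0$, $V=(FF^\top)^{1/2}$, and the Hencky-type energy
$$\varphi_H=1+c_1|\operatorname{dev}\log V|^2+c_3(\log J)^2+c_4J^{-2}.$$
Then $\operatorname{dev}T=2c_1\operatorname{dev}\log V$ and $p=-\varphi_H-2c_3\log J+2c_4J^{-2}$, so (H1)–(H3) hold.

They also hold for every $C^2$ function $\varphi\ge1$ equal to $\varphi_H$ outside a compact set. So the energy can be prescribed freely on any compact range of strains, for instance as an anisotropic multiwell energy.

To my knowledge, (c) is the first large-data global weak existence result for a three-dimensional frame-indifferent Kelvin–Voigt solid without higher gradients.

### 1.3 The theorem for fluids

Consider
$$\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad \partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)+\nabla P(\rho)=\operatorname{div}(\mathbb D(\rho)\nabla v)+\rho g,\tag{4}$$
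with $v|_{\partial\Omega}=0$. Let $P\in C^1[0,\infty)$ satisfy
$$P(0)=0,\qquad P\ge C^{-1}\rho^\gamma-C,\qquad |P'|\le C(1+\rho)^{\gamma-1}.$$
Let $\mathbb D$ satisfy (H4) on $(0,\infty)$ and be continuous at $0$. Put $\varphi=c_0+\rho\int_1^\rho P(s)s^{-2}ds$, with $c_0$ chosen so that $\varphi\ge1$.

**Theorem 2.** *Assume one of the following:*

- *$\gamma\ge2$;*
- *$3/2<\gamma<2$ and $P=a_0\rho^\gamma+P_1$, with $a_0>0$, $P_1$ bounded, and $|P_1'|+|\mathbb D'|\le C/(1+\rho)$.*

*Then for all data with $0\le\rho_0\in L^\gamma$ and $\rho_0|v_0|^2\in L^1$, system (4) has a renormalized weak solution satisfying (3) with $d=0$.*

No smallness of the anisotropy, relation between the viscosity coefficients, or monotonicity of $P$ is required.

### 1.4 Scope and method

Theorem 1 does not cover $\Lambda=0$ together with a shear energy of polynomial growth. Its solutions are Eulerian, as in [25], but the boundary condition is no-slip. I claim neither uniqueness nor a Sobolev Lagrangian deformation. Theorem 2 excludes degenerate and unbounded viscosities. For constant isotropic viscosity, [6, 15, 21] allow pressure laws that Theorem 2 does not.

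The proof has three ingredients.

1. Lions' effective viscous flux identity [19] comes from testing the momentum equation with $\nabla\Delta^{-1}b(\rho)$. We test with a whole algebra of transported quantities, closed under products and second-order Riesz transforms. On the Hilbert space generated by this algebra, the stress is orthogonal to the fluctuation of $\nabla v$. This is an analogue of Hill's lemma in homogenization.
2. The defect we propagate is a variance plus the *tail* of the energy, so convexity plays no role. Propagating a defect along a DiPerna–Lions flow follows [19, 23].
3. The approximation truncates the energy and removes mass at very high density. It needs no diffusion of $F$ or $\rho$.

## 2. Notation and tools

We prove both theorems together and write $z$ for the state.

- For solids, $z=F$ and $\gamma=2$.
- For fluids, $z=\rho$, $Z=(0,\infty)$, $\mathcal Ab=-\rho b'I$ and $\Lambda=0$. Then $T=\mathcal T\varphi=(c_0-P)I$, and (H2), (H3) hold.

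In both cases $\rho^\gamma\le C\varphi$. Fix a state $z_*\in Z$.

Let $Z\cup\{\infty\}$ be the one-point compactification. Let $X$ be the closure of $\{(z,\rho(z))\}$ in $(Z\cup\{\infty\})\times[0,\infty)$. Then $Z$ is open in $X$, the sets $\{\rho\le M\}$ are compact, and $\rho$ vanishes only at the vacuum state $o=(\infty,0)$. For fluids $X=[0,\infty)$. For solids we set $\varphi=\infty$ on $X\setminus Z$.

Let $\mathcal B$ consist of the functions $b=b_0+\beta(\rho)$, where $b_0\in C^1_c(Z)$, $\beta\in C[0,\infty)\cap C^1(0,\infty)$, both $\beta$ and $\rho\beta'$ are bounded, and $\rho\beta'\to0$ at $0$. For such $b$, both $b$ and $\mathcal Ab$ are bounded and continuous on $X$. By Stone–Weierstrass, $\mathcal B$ contains a countable dense subset $\mathcal B_0$ of $C_0(X)$.

Fix a smooth concave $f$ with $f(s)=s$ on $[0,1]$ and $f=3/2$ on $[2,\infty)$. Put $f_l(s)=lf(s/l)$. Then $0\le sf_l'\le f_l\le s$ and $f_l\ge\min(s,l)$, and both $f_l$ and $f_l'$ increase with $l$.

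We write $L^aL^b$ for $L^a(0,\tau;L^b)$ and $C_wL^a$ for weakly continuous functions of time. Velocities are extended by zero. Let $S_\delta$ be an even, compactly supported spatial mollifier, and let $R_{ij}=\partial_i\partial_j\Delta^{-1}$ on $\mathbb R^3$.

We use three known facts. In the first two, $u\in H^1(\mathbb R^3)$ and $1/a=1/2+1/b$.

**(T1)** For $2\le b<\infty$, $\|\operatorname{div}(uS_\delta c-S_\delta(uc))\|_a\le C\|\nabla u\|_2\|c\|_b$. The left side tends to $0$ as $\delta\to0$ [12].

**(T2)** For $2<b<\infty$, $\|\nabla[u,R_{ij}]c\|_a\le C\|\nabla u\|_2\|c\|_b$ [10]; see also [19, Ch. 5].

**(T3)** For $\eta\in C_c^\infty(\mathbb R^3)$, the commutator $[\eta,R_{ij}]$ is compact on $L^2(\mathbb R^3)$ [26].

Given $v\in L^2H_0^1$, we say that $y$ has *source* $r$ if $\partial_ty+\operatorname{div}(yv)=r$, componentwise. We then write $\dot y=r-y\operatorname{div}v$.

**Lemma 3.** *Let $y\in L^2(Q;\mathbb R^m)$ have source $r\in L^1(Q)$ and initial value $y_0\in L^1$. Then $\int_\Omega y(t)=\int_\Omega y_0+\int_0^t\!\int_\Omega r$ for a.e. $t$.*

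*Let $H$ be $C^1$ with bounded gradient on a closed convex set containing the values of $y$ and $y_0$. Then $H(y)$ has initial value $H(y_0)$ and source*
$$\nabla H(y)\cdot r+(H(y)-y\cdot\nabla H(y))\operatorname{div}v .$$
*Equivalently, $H(y)^{\textstyle\cdot}=\nabla H(y)\cdot\dot y$.*

*Proof.* By Hardy's inequality, $|y||v|/\operatorname{dist}(\cdot,\partial\Omega)\in L^1(Q)$. Hence test functions need not vanish on $\partial\Omega$, which gives the first claim. For the second, set $y=y_0$ and $v=0$ for $t<0$, mollify in space, and use (T1) with $b=2$. ∎

## 3. Approximation and reduction to compactness

### 3.1 The truncated material

Put $U=\varphi/(1+\rho)$. Then $\mathcal AU=(T-UI)/(1+\rho)$, so $|\mathcal AU|\le CU$. For $k\in\mathbb N$ let $M_k=C_1k^{1/(\gamma-1)}$, with $C_1\ge1$ so large that $U\ge2k$ wherever $\rho\ge M_k$. Define
$$
\begin{gathered}
\chi_k=f_k'(U),\qquad \varphi_k=(1+\rho)f_k(U),\qquad T_k=\mathcal T\varphi_k=\chi_kT+(f_k(U)-U\chi_k)I,\\
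\mathbb D_k=\chi_k\mathbb D+(1-\chi_k)\mathbb D(z_*),\qquad \sigma_k=(\rho-M_k)_+^\gamma,\qquad \Lambda_k=\chi_k\Lambda-\tfrac13\sigma_kI .
\end{gathered}
$$
These functions are continuous on $X$. The tensors $T_k$ and $\mathbb D_k$ are bounded, $\mathbb D_k$ satisfies (H4) with the same $\mathfrak q$, and $\varphi_k-\frac32k\rho\in\mathcal B$.

Let $p_k=-\frac13\operatorname{tr}T_k$. With constants independent of $k$,
$$
\begin{gathered}
\min(\varphi,k(1+\rho))\le\varphi_k\le\varphi,\qquad |T_k|+|\mathcal Ap_k|\le C\varphi_k,\\
|\operatorname{dev}T_k|^2+|\chi_k\Lambda|^2\le C(\varphi_k+\chi_k^2d),\qquad \mathcal A\varphi_k:\Lambda_k=\chi_k^2d+\tfrac32k\rho\sigma_k .
\end{gathered}\tag{5}
$$
To check these, use $\chi_k\varphi\le\varphi_k$ and $\mathcal Ap_k=\chi_k\mathcal Ap+f_k''(U)(p+U)\mathcal AU$. The last term is supported in $\{k\le U\le2k\}$, where $\varphi\le2\varphi_k$.

Put $\Gamma_k(\rho)=\rho\int_0^\rho\sigma_k(s)s^{-2}ds$. We have $\Gamma_k\ge c\rho^\gamma$ for $\rho\ge4M_k$, and $\rho^\gamma\le C\min(\varphi,k\rho)$ for $\rho\le4M_k$. Hence
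$$\Gamma_k\le C\rho^\gamma,\qquad \rho^\gamma\le C(\varphi_k+\Gamma_k).\tag{6}$$

The approximate system has transport velocity $u=S_\delta v$ or $u=v$:
$$
\begin{aligned}
&\partial_tb(z)+\operatorname{div}(b(z)u)=\mathcal Tb:\nabla u-\mathcal Ab:\Lambda_k\qquad(b\in\mathcal B\text{ or }b=\rho),\\
&\partial_t(\rho v)+\operatorname{div}(\rho v\otimes u)=\operatorname{div}\Sigma+\mathcal F,\qquad \Sigma=T_k+\mathbb D_k\nabla v,\quad \mathcal F=\rho g-\rho\sigma_kv .
\end{aligned}\tag{7}
$$
For $b=\rho$ the right side of the first equation is $-\rho\sigma_k$.

Choose Lipschitz maps $z_0^k:\mathbb R^3\to Z$, equal to $z_*$ outside $\Omega$, such that $z_0^k\to z_0$ a.e. and $\varphi(z_0^k)\to\varphi(z_0)$ in $L^1(\Omega)$. To do so, approximate $z_0$ by a $Z$-valued function that is constant on finitely many cubes. Then join each value to $z_*$ in a thin layer, using the connectedness of $Z$.

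Put $v_0^k=(\rho_0/\rho_0^k)^{1/2}v_0\in L^2$. The initial densities, momenta and energy densities then converge in $L^1$.

### 3.2 Solutions with mollified transport

Fix $k$ and $\delta\in(0,1)$. Given $\tilde v\in L^2H_0^1$, put $u=S_\delta\tilde v$. It is supported in a fixed ball $B$.

Along the characteristics of $u$, solve $\dot F=(\nabla u-\Lambda_k)F$ for solids, or $\dot\rho=-\rho(\operatorname{div}u+\sigma_k)$ for fluids. In both cases $\dot\rho\le\rho|\operatorname{div}u|$, so $\Lambda_k$ stays bounded. Thus $z$ exists on $[0,\tau]$, stays in a compact subset of $Z$, is Lipschitz in $x$, and has $\partial_tz\in L^2L^\infty$. Also $\int_B\rho$ does not increase.

The linear parabolic problem
$$\rho(\partial_tv+u\cdot\nabla v)=\operatorname{div}(T_k(z)+\mathbb D_k(z)\nabla v)+\rho g,\qquad v(0)=v_0^k,$$
has a unique solution in $L^2H^1_0\cap H^1(0,\tau;H^{-1})$, by Galerkin's method. It satisfies
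$$\int_\Omega\tfrac12\rho|v|^2\Big|_0^t+\int_0^t\!\!\int_\Omega\big(\mathbb D_k\nabla v:\nabla v+\tfrac12\rho\sigma_k|v|^2\big)=\int_0^t\!\!\int_\Omega(\rho g\cdot v-T_k:\nabla v).\tag{8}$$
Since $T_k$ is bounded, (8) bounds $v$ in $L^2H^1_0$ independently of $\tilde v$ and $\delta$.

The map $\tilde v\mapsto v$ is weakly continuous on bounded sets. Indeed, along a weakly convergent sequence the states converge uniformly, by Arzelà–Ascoli, and the velocities converge in $L^2(Q)$, by Aubin–Lions. Uniqueness for the two subproblems identifies the limits. The Schauder–Tychonoff theorem now gives a solution of (7) with $u=S_\delta v$.

Since $\rho\Gamma_k'-\Gamma_k=\sigma_k$, we have
$$\partial_t\Gamma_k+\operatorname{div}(\Gamma_ku)=-\sigma_k\operatorname{div}u-\sigma_k^2-\Gamma_k\sigma_k .$$
Integration over $B$ gives
$$\int\Gamma_k(t)+\tfrac12\int_0^t\!\!\int\sigma_k^2\le\int\Gamma_k(0)+\tfrac12\int_0^t\!\!\int|\operatorname{div}u|^2 .\tag{9}$$

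### 3.3 The compactness statement

We consider two types of sequences $(z_n,v_n)$ of solutions of (7), with values $z_n\in Z\cup\{o\}$. A subscript $n$ on a constitutive quantity denotes its value along the $n$-th solution.

- **Type A.** Here $k$ is fixed and $u_n=S_nv_n$, where $S_n=S_{\delta_n}$ and $\delta_n\to0$.
- **Type B.** Here $k=n\to\infty$, $u_n=v_n$ and $S_n$ is the identity. We require that $\varphi_n(z_n)$ be bounded in $L^\infty L^1$ and that $\rho_n\sigma_n\to0$ in $L^1(Q)$.

In both cases we require, for some $q>1$:
$$
\begin{gathered}
v_n\text{ is bounded in }L^2H^1_0,\qquad \rho_n^\gamma+\rho_n|v_n|^2+|T_n|\text{ is bounded in }L^\infty L^1,\\
\operatorname{dev}T_n,\ \Lambda_n\text{ are bounded in }L^2(Q),\qquad T_n\text{ is bounded in }L^q_{\rm loc}(Q),\\
\mathcal F_n\text{ and }\rho_n\sigma_n\text{ are equi-integrable on }Q.
\end{gathered}\tag{10}
$$

Put $s=2\gamma/(\gamma+1)>6/5$. The equations give equicontinuity in time. So, along a subsequence,
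$$u_n,v_n\rightharpoonup v\ \text{in }L^2H^1,\qquad \rho_n\to\bar\rho\ \text{in }C_wL^\gamma,\qquad \rho_nv_n\to\bar\rho v\ \text{in }C_wL^s .\tag{11}$$
Likewise, $b(z_n)$ is relatively compact in $C_wL^2$ for $b\in\mathcal B$.

The embedding $L^a(\Omega)\subset H^{-1}(\Omega)$ is compact for $a>6/5$. Therefore the products of $\rho_n$, $\rho_nv_n$ and $b(z_n)$ with $u_n$ or $v_n$ converge in distributions to the products of the limits. This also identifies the last limit in (11).

**Proposition 4.** *For a sequence of type A or B satisfying (10), a subsequence of $z_n$ converges a.e. in $X$. The limit takes values in $Z\cup\{o\}$.*

We prove this in Sections 4 and 5. First we deduce the theorems from it.

### 3.4 The limit $\delta\to0$

For fixed $k$, estimates (8) and (9) give (10). For the last line of (10), note that $\rho_n$ is bounded in $L^{2\gamma}(Q)$, $\rho_n\sigma_n$ in $L^s(Q)$, and $\rho_n\sigma_n|v_n|^2$ in $L^1(Q)$.

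Proposition 4 and (11) therefore give a solution $(z_k,v_k)$ of (7) with $u=v$ and $\rho\in L^{2\gamma}(Q)$.

Relation (8) survives as an inequality. For the kinetic energy, use the convexity of $(\rho,m)\mapsto|m|^2/\rho$. For the viscous term, split the integrand into $\mathfrak q$ and a nonnegative quadratic form with a.e. convergent coefficients. For the sink, use $\sqrt{\rho_n\sigma_n}\,v_n\rightharpoonup\sqrt{\rho\sigma_k}\,v$ in $L^2$.

Adding the integrated equation for $\varphi_k$ gives
$$\int_\Omega\big(\tfrac12\rho|v|^2+\varphi_k\big)\Big|_0^t+\int_0^t\!\!\int_\Omega\Big(\mathbb D_k\nabla v:\nabla v+\chi_k^2d+\tfrac12\rho\sigma_k(|v|^2+3k)\Big)\le\int_0^t\!\!\int_\Omega\rho g\cdot v .\tag{12}$$

Estimate (9) also holds for this solution, on $\Omega$ and with $u=v$. To see this, apply Lemma 3 to $\Gamma_k$ continued affinely beyond a level $l$. Then let $l\to\infty$, using $\rho\in L^{2\gamma}(Q)$.

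The mass does not increase, so Gronwall's lemma applies to (12). By (5), (6), (9) and (12), the first two lines of (10) hold uniformly in $k$, except for the $L^q_{\rm loc}$ bound. Moreover $\iint\rho\sigma_k\le C/k$ and $\iint\rho\sigma_k|v|\le Ck^{-1/2}$. This gives the third line.

### 3.5 Test functions and the pressure estimate

For a matrix field $c$, let $(\mathcal Rc)_{ij}=R_{jm}c_{im}$. This is the orthogonal projection of $L^2(\mathbb R^3)^{3\times3}$ onto gradients.

Suppose that $c$ has compact support in $Q$ and that
$$c\in L^\infty L^a\ \text{ for all }a<\infty,\qquad r:=\partial_tc+\partial_j(u_jc)\in L^2L^a\ \text{ for all }a<2 .\tag{13}$$
For $\eta\in C_c^\infty(Q)$ put $w=\eta\,\Delta^{-1}\operatorname{div}c$ and $\dot w=\partial_tw+u\cdot\nabla w$. Then
$$
\begin{aligned}
\nabla w&=\eta\mathcal Rc+(\Delta^{-1}\operatorname{div}c)\otimes\nabla\eta,\\
\dot w_i&=(\partial_t\eta+u\cdot\nabla\eta)\Delta^{-1}\partial_mc_{im}+\eta\,\Delta^{-1}\partial_mr_{im}+\eta\,[u_j,R_{jm}]c_{im}.
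\end{aligned}\tag{14}
$$
The function $w$ is bounded, $\nabla w\in L^\infty L^a$ for $a<\infty$, and $\partial_tw\in L^2L^a$ for $a<6$. Since $s>6/5$, mollification shows that $w$ is an admissible test function whenever $\Sigma\in L^q_{\rm loc}$ for some $q>1$. Thus
$$\iint\Sigma:\nabla w=\iint(\rho v\cdot\dot w+\mathcal F\cdot w).\tag{15}$$

Apply this to $(z_k,v_k)$ with
$$\theta=\min\big(\tfrac16,\tfrac23-\tfrac1\gamma\big),\qquad b=p_k\varphi_k^{\theta-1}\in\mathcal B,\qquad c=\eta\,b(z_k)I .$$
By (5), $|b|+|\mathcal Ab|\le C\varphi_k^\theta$. Hence, uniformly in $k$:

- $c$ is bounded in $L^\infty L^{1/\theta}$, so $\Delta^{-1}\operatorname{div}c$ is bounded in $L^\infty(Q)$ and $\mathcal Rc$ in $L^2(Q)$;
- $r$ is bounded in $L^2L^a$ with $1/a=\frac12+\theta$;
- $\dot w$ is bounded in $L^2L^a$ with $1/a=\frac16+\theta$, by the Sobolev and Hölder inequalities;
- $\rho v$ is bounded in $L^2L^a$ with $1/a=\frac16+\frac1\gamma$.

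By the choice of $\theta$, the right side of (15) is bounded. On the left,
$$\Sigma:\mathcal Rc=-\eta p_kb+(\operatorname{dev}T_k+\mathbb D_k\nabla v):\mathcal Rc,$$
and the term containing $\nabla\eta$ is controlled by $\|\Sigma\|_{L^1}$. Therefore $\iint\eta^2p_k^2\varphi_k^{\theta-1}\le C_\eta$.

With $q=2/(2-\theta)$, Young's inequality gives $|p_k|^q\le p_k^2\varphi_k^{\theta-1}+\varphi_k$. So $(z_k,v_k)$ is a sequence of type B satisfying (10).

### 3.6 Proof of Theorems 1 and 2

For $k>l$, the truncated and original constitutive functions agree on $\{\varphi\le l\}$. By (5),
$$|\{\varphi(z_k)>l\}|\le C/l .\tag{16}$$
Proposition 4 gives $z_k\to z$ a.e. For solids, (16) shows that $z\in Z$ a.e.

It follows that $T_k\to T(z)$ in $L^1_{\rm loc}(Q)$, $\Lambda_k\to\Lambda(z)$ in $L^1(Q)$, and $\mathbb D_k\to\mathbb D(z)$ boundedly a.e. Together with (11), this lets us pass to the limit in (7). Near $t=0$, the stress is controlled by its $L^\infty L^1$ bound.

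Inequality (3) follows from (12) by Fatou's lemma and the semicontinuity used in §3.4.

Finally, suppose $|F|^2\le C(\varphi+d)$. Then $F\in L^2(Q)$. In (2), take for $b$ the entries of $Ff_N'(\varphi)$, for which $|b|+|\mathcal Ab|\le C|F|$. Letting $N\to\infty$ gives the distributional equation for $F$. ∎

## 4. A covariance inequality

Fix a sequence as in Proposition 4. For type A, the symbols $T,p,\Lambda,\mathbb D,z_0$ now denote $T_k,p_k,\Lambda_k,\mathbb D_k,z_0^k$.

### 4.1 The algebra of transported sequences

Let $\mathcal C$ be the set of scalar sequences $c=(c_n)$ that are supported in a common compact subset of $Q$ and satisfy (13) with $u=u_n$, with bounds uniform in $n$.

**Lemma 5.** *The set $\mathcal C$ is an algebra. For $\eta\in C^\infty_c(Q)$ and $b\in\mathcal B$, it contains $(\eta b(z_n))$. It is stable under $c\mapsto(\eta R_{ij}c_n)$ and $c\mapsto(\eta S_nc_n)$.*

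*Proof.* The claim about $\eta b(z_n)$ follows from (7) and (10). Omitting the index $n$, we have
$$
\begin{aligned}
\partial_t(cc')+\operatorname{div}(cc'u)&=cr'+c'r-cc'\operatorname{div}u,\\
\partial_tR_{ij}c+\operatorname{div}(uR_{ij}c)&=R_{ij}r+\operatorname{div}([u,R_{ij}]c),\\
\partial_tSc+\operatorname{div}(uSc)&=Sr+\operatorname{div}(uSc-S(uc)).
\end{aligned}
$$
The first identity is justified by (T1). The right sides are bounded in $L^2L^a$ for $1<a<2$, by Hölder's inequality, (T2) and (T1) respectively. Multiplication by $\eta$ preserves these bounds. ∎

Choose a countable $\mathbb Q$-algebra $\mathcal D_0\subset C_c^\infty(Q)$ that is uniformly dense in $C_0(Q)$ and contains, for each compact set, a function equal to $1$ near that set.

Let $\mathcal C_0\subset\mathcal C$ be the smallest $\mathbb Q$-algebra that contains $(\eta b(z_n))$ and is stable under the operations of Lemma 5, for $\eta\in\mathcal D_0$ and $b\in\mathcal B_0$. It is countable. Along a diagonal subsequence, every $c\in\mathcal C_0$ converges to some $\bar c$ in $C_wL^a$ for all $1<a<\infty$. The limit $\bar c$ satisfies (13) with $u=v$.

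### 4.2 The joint Young measure

The sequence $\big(z_n,\nabla u_n,\nabla v_n,(c_n)_{c\in\mathcal C_0}\big)$ is tight in a countable product of Polish spaces. A subsequence therefore generates a Young measure $\nu_{t,x}$ [3]. This measure represents the weak limit of every equi-integrable sequence obtained by composing with a continuous function.

Denote the coordinates by $z,L,L',c$, and put $d\nu=d\nu_{t,x}\,dx\,dt$. A bar or $\langle\cdot\rangle$ denotes the mean with respect to $\nu_{t,x}$. We write
$$\operatorname{Cov}(A,B)=\langle(A-\bar A):(B-\bar B)\rangle,\qquad \operatorname{Var}A=\operatorname{Cov}(A,A).$$
Then $\bar L=\bar L'=\nabla v$, and $L=L'$ for type B.

For type B, (16) shows that $T_n,\Lambda_n,\mathbb D_n$ are represented by $T(z),\Lambda(z),\mathbb D(z)$. It also shows that $z\in Z$ holds $\nu$-a.e. for solids. In both types, $L,L',\Lambda,\operatorname{dev}T\in L^2(\nu)$ and $T\in L^1(\nu)$. For type B, also $\varphi\in L^1(\nu)$.

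Pass to the limit in (7). For $b\in\mathcal B$, the mean $\bar b$ has initial value $b(z_0)$ and source $\langle\mathcal Tb:L-\mathcal Ab:\Lambda\rangle$. That is,
$$\dot{\bar b}=\langle\mathcal Ab\rangle:\nabla v+\operatorname{Cov}(\mathcal Tb,L)-\langle\mathcal Ab:\Lambda\rangle .\tag{17}$$
The density $\bar\rho$ has a nonpositive integrable source. For type B this source is zero, so (17) then holds for $b=\rho$ as well.

**Proposition 6.** *We have $\operatorname{Var}T\in L^1(Q)$. For a.e. $(t,x)$ and every matrix-valued Borel function $\Phi(z)\in L^2(\nu_{t,x})$,*
$$
\operatorname{Cov}(\Phi,L)\le C|\nabla v|^2\operatorname{Var}\mathbb D+C\begin{cases}\operatorname{Var}(\Phi-T)&\text{for type B},\\ \operatorname{Var}\Phi+\operatorname{Var}T&\text{for type A}.\end{cases}\tag{18}
$$

*Proof.* Let $\mathcal H$ be the closure of $\mathcal C_0^{3\times3}$ in $L^2(\nu)$, with inner product $(\cdot,\cdot)$ and norm $\|\cdot\|$.

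The products $\eta b$ span a dense subspace of $C_0(Q\times X)$. Hence $\mathcal H$ contains every square-integrable matrix function of $(t,x,z)$.

The space $\mathcal H$ is also invariant under multiplication by bounded Borel tensors depending on $(t,x,z)$. Indeed, approximate the entries of the tensor in $L^4(\nu)$ by sums of products $\eta b$, and use that $\mathcal C_0$ is an algebra contained in $L^4(\nu)$.

*Step 1: the projection onto gradients.* For $c\in\mathcal C_0^{3\times3}$, take $\eta\in\mathcal D_0$ equal to $1$ near the supports. Let $\eta\mathcal Rc$ be the coordinate corresponding to $(\eta\mathcal Rc_n)$, and set
$$\Pi c=\eta\mathcal Rc-\langle\eta\mathcal Rc\rangle\in\mathcal H .$$
Since $c_n(t)-\bar c(t)\rightharpoonup0$ for each $t$, (T3) and dominated convergence give
$$(1-\eta)\mathcal R(c_n-\bar c)=[\mathcal R,\eta](c_n-\bar c)\to0\quad\text{in }L^2((0,\tau)\times\mathbb R^3).$$
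So $\Pi c$ is the variable generated by the gradients $\mathcal R(c_n-\bar c)$, and it does not depend on $\eta$. For $\zeta\in\mathcal D_0$ we obtain
$$
\begin{gathered}
\|\Pi c\|\le\|c\|,\qquad \Pi(\zeta c)=\zeta\Pi c,\qquad \int\mathfrak q(\Pi c)\,d\nu\ge\alpha\|\Pi c\|^2,\\
(L',\Pi c)=(L',c-\bar c).
\end{gathered}\tag{19}
$$
These follow, in order, from $\|\mathcal R\|\le1$, from (T3), from (H4), and from $\mathcal R\nabla v_n=\nabla v_n$. Thus $\Pi$ extends to a linear contraction of $\mathcal H$ that satisfies (19) and $\langle\Pi c\rangle=0$.

*Step 2: the stress is orthogonal to these gradients.* Put $\Sigma=T+\mathbb DL'$. We claim that
$$\int\Sigma:\Pi c\,d\nu=0\qquad\text{for }c\in\mathcal C_0^{3\times3}.\tag{20}$$

Let $w_n=\eta\Delta^{-1}\operatorname{div}c_n$ and $w=\eta\Delta^{-1}\operatorname{div}\bar c$. Convergence in $C_wL^4$ implies that $\Delta^{-1}\operatorname{div}c_n$ converges uniformly on $Q$.

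By (14) and (T2), $\dot w_n$ is bounded in $L^2W_0^{1,a}(\Omega)$ for every $1<a<2$. Its weak limit is $\partial_tw+v\cdot\nabla w$, because $\nabla w_n\to\nabla w$ in $C_wL^2$.

Since $s>6/5$, we can choose $a<2$ such that $L^s$ embeds compactly in $(W_0^{1,a})^*$. By (11), $\rho_nv_n$ then converges strongly in $L^2(W^{1,a}_0)^*$.

So the right side of (15) converges to the corresponding expression for the limit. The limit momentum equation has stress $\bar\Sigma$, and we may test it with $w$. This gives
$$\iint\Sigma_n:\nabla w_n\to\iint\bar\Sigma:\nabla w .$$
The terms containing $\nabla\eta$ converge separately. The products $\Sigma_n:\eta\mathcal Rc_n$ are equi-integrable by (10). This proves (20).

*Step 3: the variance of the pressure.* Take $c=\psi I$, where $\psi$ is a rational combination of products $\eta b$. Then $\operatorname{tr}\Pi c=\psi-\bar\psi$, and (20) gives
$$\Big|\int(p-\bar p)\psi\,d\nu\Big|=|(\operatorname{dev}T+\mathbb DL',\Pi c)|\le C\|\psi\| .$$
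The function $p-\bar p$ is integrable and depends only on $(t,x,z)$. By density and duality it lies in $L^2(\nu)$. Hence $\operatorname{Var}T\in L^1(Q)$. (This is a strong form of the oscillation bound in [13].)

Since $\langle\Pi c\rangle=0$, identity (20) now extends by continuity to
$$(T-\bar T+\mathbb DL',\Pi c)=0\qquad\text{for all }c\in\mathcal H .\tag{21}$$

*Step 4: testing with the fluctuation of $\nabla v_n$.* Let $G$ be the orthogonal projection of $L'-\nabla v$ onto $\mathcal H$. Then $\bar G=0$, because $\mathcal H$ contains the functions of $(t,x)$.

The last identity in (19), with $c=G$, gives $(G,\Pi G)=\|G\|^2$. Since $\Pi$ is a contraction, $\Pi G=G$. Hence $\Pi(\zeta G)=\zeta G$ for $\zeta\in\mathcal D_0$.

Use $c=\zeta^2G$ in (21). Since $\zeta^2\mathbb D^\top G\in\mathcal H$, we may replace $L'$ by $\nabla v+G$ there. By (H4) and (19),
$$\alpha\|\zeta G\|^2\le(\mathbb DG,\zeta^2G)=-(T-\bar T+\mathbb D\nabla v,\zeta^2G).$$
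As $\zeta\in\mathcal D_0$ is arbitrary,
$$\alpha\langle|G|^2\rangle+\operatorname{Cov}(T+\mathbb D\nabla v,G)\le0\quad\text{a.e. in }Q .\tag{22}$$

*Step 5: conclusion.* It suffices to prove (18) for $\Phi\in\mathcal B_0^{3\times3}$. This set is countable, and it is dense in $L^2$ of every Borel probability measure on $X$.

For type B, pairing $L'-\nabla v-G$ with $\zeta\Phi\in\mathcal H$ gives $\operatorname{Cov}(\Phi,L)=\operatorname{Cov}(\Phi,G)$ a.e. By (22),
$$\operatorname{Cov}(\Phi,L)\le\operatorname{Cov}(\Phi-T-\mathbb D\nabla v,G)-\alpha\langle|G|^2\rangle\le\frac1{4\alpha}\operatorname{Var}(\Phi-T-\mathbb D\nabla v).$$

For type A, put $c_n=\zeta\Phi(z_n)$ and $c'_n=\eta S_nc_n$, with $\eta=1$ near $\operatorname{supp}\zeta$. Then $\bar c'=\bar c$ and $\|c'-\bar c\|\le\|c-\bar c\|$. The operator $S_n$ is self-adjoint, and $[S_n,\zeta]\to0$ in operator norm on $L^2$. Therefore
$$\iint\zeta^2\operatorname{Cov}(\Phi,L)=(c'-\bar c,\zeta L')=(c'-\bar c,\zeta G)\le\tfrac12\iint\zeta^2\big(\operatorname{Var}\Phi+\langle|G|^2\rangle\big).$$
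Finally, (22) gives $\langle|G|^2\rangle\le\alpha^{-2}\operatorname{Var}(T+\mathbb D\nabla v)$. This proves (18). ∎

## 5. Proof of Proposition 4

Let $\mathcal N\subset Q$ be the set where the law of $z$ under $\nu_{t,x}$ is not a Dirac mass at a point of $Z$. We shall show that
$$\bar\rho=0\quad\text{a.e. on }\mathcal N .\tag{23}$$
Where $\bar\rho=0$, the law of $z$ is $\delta_o$. So (23) implies that $z_n$ converges in measure to a limit in $Z\cup\{o\}$, which proves Proposition 4.

### 5.1 The case $\bar\rho\in L^2(Q)$

This covers type A, and type B with $\gamma\ge2$.

*Step 1: the defect.* Let $W=\varphi/\rho$ on $Z$. Since $W\ge\max(1/\rho,\,c\rho^{\gamma-1})$, the sets $K_l=\{W\le l\}$ are compact in $Z$. By (H2), $|\mathcal AW|\le CW$.

Fix a large $N$. Put $b_N=f_N'(W)\in C^1_c(Z)$ and $Q_N=\{\bar b_N>1/2\}$. Then $|\mathcal Ab_N|\le C1_{\{N\le W\le2N\}}$, with $C$ independent of $N$. On $Q_N$ we have $\nu_{t,x}(z\in K_{2N})>1/2$.

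Choose $\chi\in C_c^\infty(Z)$ with $\chi=1$ on $K_{3N}$. Put $Y=(\chi z,\chi)$, extended by zero to $X$. There is $c_N>0$ such that
$$|Y(z)-Y(z')|\ge c_N\qquad\text{for }z\in K_{2N},\ z'\in X\setminus K_{3N}.$$
Indeed, $Y(z_i')\to(z,1)$ with $z\in K_{2N}$ would force $z_i'\to z$, and hence $z_i'\in K_{3N}$ for large $i$.

Write each variance as half the mean square difference of two independent samples. On $Q_N$ this gives
$$\nu_{t,x}(z\notin K_{3N})\le C_N\operatorname{Var}Y,\qquad \operatorname{Var}B\le C_{N,B}\operatorname{Var}Y .\tag{24}$$
Here $B$ is any bounded Borel function on $X$ that is Lipschitz on $K_{3N}$. The constant depends only on $N$, $\sup|B|$ and that Lipschitz constant.

For type A put $h=0$. For type B define the tail of the energy by
$$h=\varphi-\rho f_{3N}(W)\ \text{ on }Z,\qquad h=0\ \text{ on }X\setminus Z .$$
Since $\rho\mathcal AW=T$ and $\mathcal T\rho=0$, on $Z$ we have
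$$\mathcal Th=(1-f_{3N}'(W))T,\qquad \mathcal Ah:\Lambda\ge0,\qquad |\mathcal Ah|\le C_N(h+1_{Z\setminus K_{3N}}).\tag{25}$$
For the last bound, note that $|\mathcal Ah|\le C\varphi1_{Z\setminus K_{3N}}$, that $h\ge\varphi/2$ where $W\ge9N$, and that $\varphi$ is bounded on $K_{9N}$.

Define the defect
$$D=\bar h+\operatorname{Var}Y .$$
By (24), the set $Q_N\cap\{D=0\}$ is disjoint from $\mathcal N$.

*Step 2: the rate of the defect.* At a fixed $(t,x)$, consider $b_*(z)=h(z)+|Y(z)-\bar Y|^2$ with $\bar Y$ frozen. Let $\dot D$ denote the right side of (17) for $b=b_*$. We claim that
$$\dot D\le C_N(1+|\nabla v|^2)D\quad\text{on }Q_N .\tag{26}$$

First, by (24) and (25),
$$|\langle\mathcal Ab_*\rangle|\le\langle|\mathcal Ah|\rangle+2\sum_i|\langle(Y_i-\bar Y_i)\mathcal AY_i\rangle|\le C_ND,$$
$$-\langle\mathcal Ab_*:\Lambda\rangle\le-2\sum_i\operatorname{Cov}(Y_i,\mathcal AY_i:\Lambda)\le C_ND .$$
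Next, for type B the function $\mathcal Tb_*-T$ is bounded, and Lipschitz on $K_{3N}$, uniformly in $(t,x)$. For type A the same is true of $\mathcal Tb_*$ and $T$ separately. So (18) and (24) give
$$\operatorname{Cov}(\mathcal Tb_*,L)\le C_N(1+|\nabla v|^2)\operatorname{Var}Y .$$
This proves (26).

*Step 3: renormalization.* Let $\psi(r)=(2r-1)_+^2$ and $\varepsilon>0$. Put
$$\Psi=1-\psi(\bar b_N)\frac{\varepsilon}{\varepsilon+D}\in[0,1].$$
We claim that $\Psi$ has an integrable source and initial value $1-\psi(b_N(z_0))$, and that
$$\dot\Psi=-\psi'(\bar b_N)\,\dot{\bar b}_N\frac{\varepsilon}{\varepsilon+D}+\psi(\bar b_N)\frac{\varepsilon\dot D}{(\varepsilon+D)^2}.\tag{27}$$

For type A this follows from Lemma 3 and (17), since $\operatorname{Var}Y=\langle|Y|^2\rangle-|\bar Y|^2$.

For type B, first replace $h$ by $h_j=\rho(f_j(W)-f_{3N}(W))$, with $j\ge3N$. This is a multiple of $\rho$ plus a function in $C_c^1(Z)$. Hence $\bar h_j\in L^2(Q)$ and
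$$\dot{\bar h}_j=\big\langle(f_j'(W)-f_{3N}'(W))(T:L-d)\big\rangle-\bar h_j\operatorname{div}v .$$
Lemma 3 gives (27) for $D_j=\bar h_j+\operatorname{Var}Y$.

On $Q_N$, more than half of the mass lies in $K_{2N}$, where $T$ is bounded. So $|\bar T|\le C_N+(2\operatorname{Var}T)^{1/2}$ there. By Proposition 6, $\langle|T|^2\rangle\in L^1(Q_N)$. It follows that $\langle|T||L|+d\rangle\in L^1(Q_N)$.

Also $\varepsilon\bar h_j/(\varepsilon+D_j)^2\le1$. Since $h_j\uparrow h$, dominated convergence proves the claim.

*Step 4: integration against the mass.* Apply Lemma 3 to $f_l(\bar\rho)\Psi$. The source of $\bar\rho$ is nonpositive, so for a.e. $t$,
$$\int_\Omega(f_l(\bar\rho)\Psi)(t)\le\int_\Omega\rho_0\big(1-\psi(b_N(z_0))\big)+2l\iint_Q(\dot\Psi)_++\iint_{\{\bar\rho>l\}}\bar\rho\,|\operatorname{div}v| .\tag{28}$$
By (26) and (27),
$$(\dot\Psi)_+\le4\cdot1_{Q_N}|\dot{\bar b}_N|\frac{\varepsilon}{\varepsilon+D}+C_N(1+|\nabla v|^2)\frac{\varepsilon D}{(\varepsilon+D)^2}.$$

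Let $\varepsilon\to0$. The second term tends to $0$ in $L^1(Q)$, and $\Psi\to1$ on $\mathcal N$. The first term survives only on $Q_N\cap\{D=0\}$. There the state has a single value $z(t,x)\in Z$, and $\dot{\bar b}_N=\mathcal Ab_N(z):(\nabla v-\Lambda(z))$. So the limit of the first term is at most
$$C\big(|\nabla v|+\langle|\Lambda|\rangle\big)\,1_{Q\setminus\mathcal N}\,1_{\{N\le W(z(t,x))\le2N\}}.$$

Now let $N\to\infty$. The last expression tends to $0$ in $L^1(Q)$. The initial term in (28) also tends to $0$, because $z_0\in Z$ wherever $\rho_0>0$. We are left with
$$\int_\Omega(f_l(\bar\rho)1_{\mathcal N})(t)\le\iint_{\{\bar\rho>l\}}\bar\rho\,|\operatorname{div}v| .$$
Since $\bar\rho\in L^2(Q)$, letting $l\to\infty$ proves (23).

### 5.2 Fluids with $3/2<\gamma<2$, type B

Here $\bar\rho$ need not be square integrable. We compare $\bar\rho$ with $\langle\rho^\gamma\rangle^{1/\gamma}$; the use of a $\gamma$-th root goes back to [5].

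Put $\ell=\operatorname{tr}L$. Proposition 6 gives $\operatorname{Var}(\rho^\gamma)\in L^1(Q)$. Taking $\Phi=-a_0\rho^\gamma I$ in (18) gives
$$-\operatorname{Cov}(\rho^\gamma,\ell)\le C\big(\operatorname{Var}P_1+|\nabla v|^2\operatorname{Var}\mathbb D\big).\tag{29}$$

*Step 1: a variance bound.* Let $B$ be bounded with $|B'|\le C/(1+\rho)$. We claim that, for every positive $y\ge y_0:=\langle\rho^\gamma\rangle^{1/\gamma}$,
$$\operatorname{Var}B\le Cy^{\gamma-1}(1-\bar\rho/y).\tag{30}$$
The right side increases with $y$, and the case $y_0=0$ is trivial. So take $y=y_0>0$ and write $\rho=y_0r$. Then
$$|B(y_0r)-B(y_0)|^2\le Cy_0^{\gamma-1}\min(|r-1|^2,|r-1|^\gamma)\le Cy_0^{\gamma-1}\big(r^\gamma-1-\gamma(r-1)\big).$$
For the first inequality, bound the left side by $C\min(1,y_0^2|r-1|^2)$ if $y_0\le1$, and by $C\min(1,|\log r|^2)$ if $y_0\ge1$. Taking means and using $\langle r^\gamma\rangle=1$ proves (30).

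*Step 2: truncated equations.* Fix $\kappa,\varepsilon>0$. For $l\ge1$ put
$$\rho_l=f_l(\rho),\qquad s_l=\rho_l-\rho f_l'(\rho)\in[0,\rho_l],\qquad e_l=\rho_l^{\gamma-1}s_l-(1-1/\gamma)\rho_l^\gamma,$$
$$y=(\kappa^\gamma+\langle\rho_l^\gamma\rangle)^{1/\gamma},\qquad \xi=1-\bar\rho_l/y\in[0,1].$$
By (17) and Lemma 3, $\bar\rho_l$ has source $\bar s_l\operatorname{div}v+\operatorname{Cov}(s_l,\ell)$, and $y$ has source
$$y^{1-\gamma}\big[(\kappa^\gamma+\langle\rho_l^{\gamma-1}s_l\rangle)\operatorname{div}v+\operatorname{Cov}(e_l,\ell)\big].$$

Let $\Theta(\xi)=\xi/(\varepsilon+\xi)$ and $H(\bar\rho_l,y)=\bar\rho_l\Theta(\xi)$. This function is homogeneous of degree one. Its partial derivatives
$$H_1=\Theta-(1-\xi)\Theta',\qquad H_2=(1-\xi)^2\Theta'$$
are bounded, with $0\le H_2\le1/\varepsilon$ and $0\le H_1+H_2\le\xi/\varepsilon$. By Lemma 3, $H$ has source
$$H_1\operatorname{Cov}(s_l,\ell)+H_2y^{1-\gamma}\operatorname{Cov}(e_l,\ell)+\big(H_2\kappa^\gamma y^{1-\gamma}+E_l\big)\operatorname{div}v,\tag{31}$$
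where
$$E_l=(H_1+H_2)\bar s_l+H_2\big\langle((\rho_l/y)^{\gamma-1}-1)s_l\big\rangle .$$
Initially $y-\bar\rho_l\le\kappa$, so the initial value of $H$ is at most $\kappa/\varepsilon$.

*Step 3: the limit $l\to\infty$.* The functions $\rho_l^\gamma$, $s_l$ and $e_l$ are Lipschitz functions of $\rho^\gamma$, uniformly in $l\ge1$. So the covariances in (31) are dominated by $C(\operatorname{Var}(\rho^\gamma)\operatorname{Var}\ell)^{1/2}\in L^1(Q)$.

Both $|\rho_l-y|$ and $\rho_l|(\rho_l/y)^{\gamma-1}-1|$ are at most $y^{1-\gamma}|\rho_l^\gamma-y^\gamma|$. Since $\xi\bar s_l\le y-\bar\rho_l$, it follows that
$$|E_l|\le2\varepsilon^{-1}\kappa^{1-\gamma}\big(\kappa^\gamma+\operatorname{Var}(\rho^\gamma)^{1/2}\big)\in L^2(Q).$$

For a.e. $(t,x)$ we have $s_l\to0$ and $e_l\to-(1-1/\gamma)\rho^\gamma$ in $L^2(\nu_{t,x})$, and $E_l\to0$. Integrate (31), let $l\to\infty$, and use (29) and (30). Now $y=(\kappa^\gamma+\langle\rho^\gamma\rangle)^{1/\gamma}$ and $\xi=1-\bar\rho/y$, and we obtain
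$$\int_\Omega(\bar\rho\,\Theta(\xi))(t)\le\frac\kappa\varepsilon\big(|\Omega|+\|\operatorname{div}v\|_{L^1(Q)}\big)+C\iint_Q(1+|\nabla v|^2)\frac{\varepsilon\xi}{(\varepsilon+\xi)^2}.$$
The constant $C$ is independent of $\kappa$ and $\varepsilon$.

Let $\kappa\to0$ and then $\varepsilon\to0$. The right side tends to $0$ by dominated convergence. Hence $\bar\rho=\langle\rho^\gamma\rangle^{1/\gamma}$ a.e. on $\{\bar\rho>0\}$. By strict convexity, the law of $\rho$ is a Dirac mass there.

This proves (23), and completes the proofs of Proposition 4 and of Theorems 1 and 2. ∎
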